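\documentclass[12pt]{article}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{dsfont}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Kp}{K_{\rm per}}
\newcommand{\Rp}{\mathcal{R}_{\rm per}}

\begin{document}

\title{Steady solutions for the Navier--Stokes equations on the torus: finite energy up to the Lions exponent, and logarithmic point singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract} For $d\geq 3$, the unforced Navier--Stokes equations on $\T^d$ with dissipation $(-\Delta)^\alpha$ have a non-trivial steady solution of finite energy if and only if $\alpha\leq\frac{d+2}4$. At the endpoint, our solution is smooth outside one point, and uniqueness in $\mathcal{C}([0,T],L^2)$ fails for every initial value. For the classical 2D equations, we construct a steady solution with one singular point, which belongs to $L^{2,q}$ for every $q>2$, and we classify the isolated singularities of size $o(1/|x|)$.
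\end{abstract}

\section*{Introduction}
Let $d\geq 2$ and $\alpha>0$. We study the equations
\begin{equation}\label{steady}\left\{\begin{split} &(-\Delta)^\alpha\vec u+\mathbb{P}\Div(\vec u\otimes\vec u)=0\\ &\Div\vec u=0,\qquad \int_{\T^d}\vec u\,dx=0\end{split}\right.\end{equation}
on $\T^d=\R^d/2\pi\mathbb{Z}^d$, where $\mathbb{P}$ is the Leray projection. By the energy identity, the only smooth solution is $\vec u=0$. We ask how mild the singularities of a non-trivial solution can be.

For $d=2$ and $\alpha=1$, Lemari\'e-Rieusset \cite{LEM} found non-trivial solutions in $H^{-1}\cap BMO^{-1}$, as lacunary Fourier series, and proved that there is none in the Lorentz space $L^{2,1}$. His problem is the first of the energy-critical family $\alpha=\frac{d+2}4$. This is the exponent from which the energy method of J.-L. Lions \cite{LIO} gives global well-posedness of the Cauchy problem. Cheskidov and Hou \cite{CHE} showed that non-trivial square integrable solutions exist for $\alpha<\frac{d+1}4$, and do not exist for $\alpha>\frac{d+2}4$. Our main result locates the threshold, and shows that it is attained when $d\geq3$.

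\begin{theorem}\label{main} Let $d\geq 2$, $\alpha>0$ and $(d,\alpha)\neq(2,1)$. The equations (\ref{steady}) have a non-trivial solution in $L^2(\T^d)$ if and only if $\alpha\leq \frac{d+2}4$.
\end{theorem}

At the threshold, the solutions do not come from convex integration. They are classical solutions away from one point, and have an explicit behaviour at this point. They exist for $(d,\alpha)=(2,1)$ as well, but their energy then diverges like an iterated logarithm. This leads to the following definition.

\begin{definition}[Steady solutions]\label{def} A divergence free vector field $\vec u\in L^1(\T^d)$ with mean value $0$ is a solution of (\ref{steady}) if it belongs to $L^2$ and satisfies (\ref{steady}) in $\mathcal{D}'$, or if it is smooth outside a finite set $Z$ and
$$(-\Delta)^\alpha\vec u+\lim_{\delta\to0}\mathbb{P}\Div\left(\mathds{1}_{{\rm dist}(x,Z)>\delta}\ \vec u\otimes\vec u\right)=0\quad\text{in }\mathcal{D}'(\T^d).$$
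\end{definition}

Thus, no force is allowed at the singular points. In the plane, we use polar coordinates $(r,\theta)$ and the associated frame $(\vec e_r,\vec e_\theta)$.

\begin{theorem}\label{point} Let $d\geq2$. There exists $\alpha_0<\frac{d+2}4$ such that, for $\alpha_0<\alpha\leq\frac{d+2}4$, the equations (\ref{steady}) have an unbounded solution $\vec u$, smooth on $\T^d\setminus\{0\}$, with the following behaviour as $x\to0$.
\begin{itemize}
\item[(i)] If $d\geq3$ and $\alpha=\frac{d+2}4$, then, for some smooth $\vec\Phi\not\equiv0$,
$$\vec u(x)=\frac{\vec\Phi(x/|x|)+o(1)}{|x|^{d/2}\,\ln(1/|x|)},$$
and $\vec u\in L^{2,q}\cap B^{d/2}_{1,q}$ for every $q>1$. In particular, $\vec u\in L^2$.
\item[(ii)] If $d=2$ and $\alpha=1$, then
$$\vec u(x)=\frac{\sqrt{48}\,\cos(2\theta)\,\vec e_r+o(1)}{r\,\sqrt{\ln(1/r)}},$$
and $\vec u\in L^{2,q}\cap B^{1}_{1,q}$ for every $q>2$.
\item[(iii)] If $\alpha_0<\alpha<\frac{d+2}4$, then $|\vec u(x)|\leq C|x|^{1-2\alpha}$, so that $\vec u$ belongs to the critical space $L^{\frac d{2\alpha-1},\infty}\subset L^2$.
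\end{itemize}
In cases (i) and (ii), there is a family $(\vec u_\epsilon)_{0<\epsilon<\epsilon_0}$ of pairwise distinct such solutions, which tends to $0$ in each of the above spaces as $\epsilon\to0$.
\end{theorem}

In the rest of the range, we use the same mechanism at many points simultaneously.

\begin{theorem}\label{below} Let $d\geq2$ and $\frac12<\alpha<\frac{d+2}4$. The equations (\ref{steady}) have non-trivial solutions in $L^2\cap\bigcap_{q>1}B^{1-2\alpha}_{\infty,q}$. For each $q>1$, these solutions can be taken arbitrarily small in $L^2\cap B^{1-2\alpha}_{\infty,q}$, and every smooth divergence free vector field with mean value $0$ is a limit of such solutions in $B^{1-2\alpha}_{\infty,q}$.
\end{theorem}

Theorem \ref{main} leaves out the case $(d,\alpha)=(2,1)$, where we do not treat general square integrable solutions. What we prove there is that the singularity in (ii), constant included, is the only possible one below the self-similar rate, apart from point forces.

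\begin{theorem}\label{class} Let $(\vec u,p)$ be a smooth solution of $\Delta\vec u=\vec u\cdot\vec\nabla\vec u+\vec\nabla p$, $\Div\vec u=0$ in a punctured neighbourhood of $0$ in $\R^2$, with $\vec u=o(1/r)$. Then one of the following holds.
\begin{itemize}
\item[(a)] $\vec u=O(\ln(1/r))$, and $\vec u$ solves the equations across the origin with a point force $\vec b\,\delta_0$. If $\vec b=0$, then $\vec u$ is smooth.
\item[(b)] There exists $\theta_0$ such that
$$\vec u(x)=\frac{\sqrt{48}\,\cos 2(\theta-\theta_0)}{r\,\sqrt{\ln(1/r)}}\,\vec e_r+O\Big(\frac1{r\ln(1/r)}\Big).$$
\end{itemize}
\end{theorem}

All these results rest on one observation. A concentrated stress $\vec n\otimes\vec n$ generates a Stokes flow $\vec v$, and the stress $\int\vec v\otimes\vec v\,dx$ of this flow reinforces the original one. A stress may therefore be replaced by a slightly weaker stress acting at a smaller scale, and nothing is left after infinitely many scales. The coefficient of this gain contains the factor $d-2$. For the classical 2D equations, the gain only appears at the next order.

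Section 1 compares these statements with earlier work, and Section 2 computes the gain. Theorem \ref{point} is proved in Section 3, Theorems \ref{below} and \ref{main} in Section 4, and Theorem \ref{class} in Section 5. Section 6 deals with the Cauchy problem.

\section{Singular steady solutions: known results.}

\subsection*{Case $\vec u\notin L^2$.}
The solutions of \cite{LEM} were improved to $\bigcap_{0<\epsilon<1}(L^{2-\epsilon}\cap H^{-\epsilon})(\T^2)$ by Ashkarian, Bhargava, Gismondi and Novack \cite{ASH}. Cheskidov and Hou \cite{CHE} reached all Besov spaces with negative regularity, for all $d$ and $\alpha$. For $d\geq3$ and $\alpha=1$, Fujii \cite{FUJa} obtained solutions in $B^0_{d,q}$, $q>2$, while small solutions vanish in the critical spaces $B^{d/p-1}_{p,q}$ with $p<d$. Theorem \ref{point} (ii) shows that dimension $2$ is different: our solution belongs to $B^{2/p-1}_{p,q}$ for all $p\geq1$ and $q>2$. Those papers define the product by absolutely convergent expansions in frequency. We use a principal value instead, and we shall see that mollification gives the same result.

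\subsection*{Case $\vec u\in L^2$.}
For $\alpha=1$, non-trivial solutions are due to Luo \cite{LUO} when $d\geq4$, and to Zhao \cite{ZHA} when $d=3$. We shall use the following results of \cite[Theorems 1.9 and 1.10]{CHE}:
\begin{itemize}
\item[$\bullet$] if $0<\alpha<\frac{d+1}4$, then (\ref{steady}) has a non-trivial solution in $L^2$;
\item[$\bullet$] if $\alpha>\frac{d+2}4$, then it has none.
\end{itemize}
The same paper proves that a solution $\vec u\in L^2$ vanishes in each of the following cases:
\begin{itemize}
\item[$\bullet$] $\alpha\leq1$ and $\vec u\in B^{1-2\alpha}_{\infty,1}$;
\item[$\bullet$] $1\leq\alpha\leq\frac{d+2}4$ and $\vec u\in B^{-1}_{p,1}$ with $p=\frac d{2\alpha-2}$;
\item[$\bullet$] $\frac12<\alpha\leq\frac{d+2}4$ and $\vec u\in L^p$ with $p>\frac d{2\alpha-1}$.
\end{itemize}
The last Besov index $1$ is optimal in the first statement when $\frac12<\alpha\leq1$ and $(d,\alpha)\neq(2,1)$, by Theorem \ref{below}. It is optimal in the second one when $\alpha=\frac{d+2}4$ and $d\geq3$, by Theorem \ref{point} (i). Theorem \ref{point} (iii) shows that the exponent $\frac d{2\alpha-1}$ cannot be lowered, but we obtain this only for $\alpha$ close to $\frac{d+2}4$.

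In the plane, Fujii \cite{FUJb} has constructed two small solutions in $L^2$ with the same singular force. His proof also uses a transfer of stress through all scales, with amplitudes $1/|j|$, in a linearized equation whose background flow is sustained by the force.

\subsection*{Case of an isolated singularity.}
For $\alpha=1$ and $d\geq3$, singularities of size $o(1/|x|)$ are removable \cite{KIM}. Self-similar solutions in the plane are studied in \cite{SVE,GUW}. Our model for Theorem \ref{point} is the scalar equation $-\Delta u=u^{d/(d-2)}$. Its singular solutions carry a logarithmic correction (Aviles \cite{AVI}), and Ni and Sacks \cite{NIS} used them to disprove uniqueness for the critical heat equation. We have no positivity at our disposal; Lemma \ref{gain} below takes its place.

\section{The stress generated by a point stress.}

Throughout the paper,
$$\beta=2\alpha-1\in(0,\tfrac d2],\qquad \gamma=d-2\beta=d+2-4\alpha\geq0.$$
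We write (\ref{steady}) as $\vec u=B(\vec u\otimes\vec u)$, where $B=-(-\Delta)^{-\alpha}\mathbb{P}\Div$ acts on fields of symmetric matrices. Its symbol is $S\mapsto -i|\xi|^{-2\alpha}P_\xi S\xi$, with $P_\xi$ the orthogonal projection on $\xi^\perp$. It depends only on the traceless part $S^\circ$ of $S$.

On $\R^d$, $B$ is the convolution with a kernel $K$, smooth outside $0$ and homogeneous of degree $\beta-d$. On $\T^d$, its kernel $\Kp$ is smooth outside $0$, and $\Kp-K$ is smooth on $(-2\pi,2\pi)^d$. Both kernels depend continuously on $\beta$. (These facts follow from a dyadic decomposition of the symbol and Poisson's formula.) We identify $\T^d$ with $[-\pi,\pi)^d$.

Let $E=(\vec e_1\otimes\vec e_1)^\circ$, and let $G$ be the group of signed permutations of the coordinates which preserve the $x_1$ axis. The $G$-invariant traceless symmetric matrices are the multiples of $E$. Hence, if $\vec v$ is $G$-equivariant and $\Omega$ is $G$-invariant,
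\begin{equation}\label{sym}\int_\Omega(\vec v\otimes\vec v)^\circ\,dx=\frac E{|E|^2}\int_\Omega\vec v\cdot E\vec v\,dx.\end{equation}
For $\sigma\in S^{d-1}$, we have $P_\sigma E\sigma=\sigma_1(\vec e_1-\sigma_1\sigma)$, so that
$$\mu(\sigma):=(P_\sigma E\sigma)\cdot E(P_\sigma E\sigma)=\sigma_1^2(1-\sigma_1^2)(1-\tfrac1d-\sigma_1^2).$$
The means of $\sigma_1^2$, $\sigma_1^4$, $\sigma_1^6$ on the sphere are $\frac1d$, $\frac3{d(d+2)}$, $\frac{15}{d(d+2)(d+4)}$. This gives
\begin{equation}\label{mean}\frac1{|S^{d-1}|}\int_{S^{d-1}}\mu\,d\sigma=\frac{(d-1)(d-2)}{d^2(d+4)}.\end{equation}

\subsection*{The remainder operator}
We use the variable $s(x)=\ln(1/|x|)$ on $\R^d$, and $s(x)=\ln^+(1/|x|)$ on $\T^d$. On $\R^d$, we define
$$\mathcal{R}F(x)=\int\left(K(x-y)-\mathds{1}_{|y|<e^{-s(x)}}K(x)\right)F(y)\,dy.$$
On $\T^d$, we define $\Rp$ by the same formula with $\Kp$.

\begin{lemma}\label{rem} Let $\frac34\leq\beta\leq\frac d2$ and $x\neq0$. If $|y|^{2\beta}|F(y)|\leq e^{|s(y)-s(x)|/2}$ for all $y$, then $|x|^\beta|\mathcal{R}F(x)|\leq C$, where $C$ depends only on $d$. The functions $\mathcal{R}F$ with $|F|\leq|y|^{-2\beta}$ are locally equicontinuous outside $0$. The same is true for $\Rp$.
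\end{lemma}
\begin{proof} The kernel is bounded by $C|y||x|^{\beta-d-1}$ for $|y|<\frac12e^{-s(x)}$, by $C|y|^{\beta-d}$ for $|y|>2|x|$, and by $C|x-y|^{\beta-d}$ elsewhere. Each of the three regions contributes $O(|x|^{-\beta})$. The same bounds show that the kernel is a continuous function of $x\neq0$ with values in $L^1(|y|^{-2\beta}dy)$.
\end{proof}

For $\frac34\leq\beta\leq\frac d2$, we define two $G$-equivariant fields on $\R^d\setminus\{0\}$, homogeneous of degree $-\beta$:
$$\vec U(x)=|x|^\gamma K(x)E,\qquad \vec U_2=\mathcal{R}(\vec U\otimes\vec U).$$
We also set
$$Q_s(\vec v)=\frac{e^{-2\beta s}}{|E|^2}\int_{S^{d-1}}(\vec v\cdot E\vec v)(e^{-s}\sigma)\,d\sigma.$$

\subsection*{The classical 2D equations}
Let $d=2$ and $\alpha=1$. Differentiating the Stokes tensor $\frac1{4\pi}(-\ln r\ \Id+\vec e_r\otimes\vec e_r)$, we find that
\begin{equation}\label{stresslet}K(x)S=\vec X_A(x):={\rm Re}(Ae^{-2i\theta})\frac{\vec e_r}r\quad\text{with } A=\frac{S_{11}-S_{22}+2iS_{12}}{4\pi}.\end{equation}

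\begin{lemma}\label{second} For $d=2$, $\alpha=1$ and $A\in\mathbb{C}$, we have
$$\mathcal{R}(\vec X_A\otimes\vec X_A)=\vec Y_A:=\frac1{24}{\rm Re}(A^2e^{-4i\theta})\frac{\vec e_r}r.$$
\end{lemma}
\begin{proof} By rotation and homogeneity, we may take $A=1$. The field $(\vec X_1\otimes\vec X_1)^\circ$ has mean value $0$ on circles. Hence $\vec v=\mathcal{R}(\vec X_1\otimes\vec X_1)$ is the limit of $K*(\mathds{1}_{|y|>\delta}\vec X_1\otimes\vec X_1)$ as $\delta\to0$. It has no flux through circles, and $\Delta\,{\rm curl}\,\vec v=\vec X_1\cdot\vec\nabla\,{\rm curl}\,\vec X_1$ outside $0$.

As $\vec v$ is divergence free and homogeneous of degree $-1$, $r\vec v\cdot\vec e_\theta$ is constant. As $\vec v$ has all the symmetries of the square, we get $\vec v=g(\theta)\vec e_r/r$, where $g$ has period $\pi/2$ and mean value $0$. The equation for the curl reads $g'''+4g'+(\cos^22\theta)'=0$, so that $g=\frac1{24}\cos4\theta$.
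\end{proof}

\subsection*{The gain}
We set $k=2$ if $d\geq3$, and $k=3$ if $d=2$.

\begin{lemma}\label{gain} For $\gamma\geq0$ small enough, and uniformly in $\gamma$, we have
$$Q_s(A\vec U+A^2\vec U_2)=cA^k+O(|A|^{k+1})\quad\text{as }A\to0,\ A\in\R,$$
where $c=c(d,\gamma)$ is positive and continuous in $\gamma$.
\end{lemma}
\begin{proof} The left-hand side is a polynomial in $A$. Its coefficients do not depend on $s$ and are continuous in $\gamma$. Thus, it is enough to check the sign of $c$ at $\gamma=0$.

Let $d\geq3$ and $\gamma=0$; then $c=Q_0(\vec U)$. Let $\varphi_\delta$ be a radial approximate identity. Up to errors which are bounded in $L^2$ as $\delta\to0$, the field $\vec U*(\varphi_\delta-\varphi_1)$ is equal to $\mathds{1}_{\delta<|x|<1}\vec U$, and its Fourier transform is equal to $-i\mathds{1}_{1<|\xi|<1/\delta}|\xi|^{-2\alpha}P_\xi E\xi$. We apply Plancherel's formula and divide by $\ln(1/\delta)$. In the limit, $c|E|^2=(2\pi)^{-d}\int\mu\,d\sigma$, which is positive by (\ref{mean}).

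Let $d=2$. The rotation of angle $\pi/2$ changes $E$ into $-E$, so that $Q_0(\vec U)=0$ for every $\gamma$. For $\gamma=0$, we have $\vec U=\vec X_{1/4\pi}$ and $\vec U_2=\vec Y_{1/4\pi}$, and
$$c=\frac2{|E|^2}\int_{S^1}\vec U\cdot E\vec U_2\,d\sigma=\frac1{12(4\pi)^3}\int_0^{2\pi}\cos^22\theta\,\cos4\theta\,d\theta=\frac1{96(4\pi)^2}.\qedhere$$
\end{proof}

\section{Steady solutions with one singular point.}

We prove Theorem \ref{point}. Let $\epsilon>0$ be small, and let $0\leq\gamma\leq c\,\epsilon^{k-1}$. The constants in this section depend neither on $\epsilon$ nor on $\gamma$. The expected amplitude of the solution is given by
$$a'=\gamma a-ca^k\quad(s\geq0),\qquad a(0)=\epsilon.$$
The function $a$ is positive and non-increasing, and $\gamma\leq ca^{k-1}$. Hence $|a'|\leq Ca^2$ and, for $\epsilon$ small,
\begin{equation}\label{slow}a(s')\leq a(s)\,e^{|s-s'|/20}.\end{equation}
On $\T^d\setminus\{0\}$, with $s=s(x)$, we define $\vec V=e^{-\gamma s}\Kp E$ and $\vec V_2=\chi\vec U_2$, where $\chi$ is a smooth radial cut-off, equal to $1$ for $|x|\leq1$ and to $0$ for $|x|\geq2$. We have
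\begin{equation}\label{VU}|x|^\beta\big(|\vec V-\vec U|+|\vec V_2-\vec U_2|\big)\leq Ce^{-s/4}.\end{equation}
We look for a solution
\begin{equation}\label{ansatz}\vec u=A(s)\vec V+A(s)^2\vec V_2+\vec w,\end{equation}
where $\vec w$ belongs to the set $\mathcal{W}$ of continuous $G$-equivariant fields on $\T^d\setminus\{0\}$ such that
$$|x|^\beta|\vec w(x)|\leq a(s)^{5/2}+a(s)^{3/2}e^{-s/4}.$$
This set is convex, and closed for the topology of locally uniform convergence.

\subsection*{The amplitude}
Given $\vec w\in\mathcal{W}$, we define $A$ by
\begin{equation}\label{ode}A'=\gamma A-Q_s(A\vec V+A^2\vec V_2+\vec w),\qquad A(0)=\epsilon.\end{equation}
The right-hand side is a polynomial in $A$, with coefficients continuous in $s$. Let $z=A/a$. As long as $|z-1|\leq\frac12$, Lemma \ref{gain} and (\ref{VU}) give
$$A'=\gamma A-cA^k+O(a^{k+1/2}+a^2e^{-s/4}),$$
that is, $z'=ca^{k-1}(z-z^k)+O(a^{k-1/2}+ae^{-s/4})$. Hence, almost everywhere,
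\begin{equation}\label{zz}|z-1|'\leq-\frac c2\,a^{k-1}\left(|z-1|-C\sqrt a\right)+C\epsilon\, e^{-s/4}.\end{equation}
Since $z(0)=1$ and $a\leq\epsilon$, we get $|z-1|\leq C\sqrt\epsilon$. For $\epsilon$ small, $A$ is therefore defined on $[0,+\infty)$, with
\begin{equation}\label{Aest}|A-a|\leq C\sqrt\epsilon\,a,\qquad|A'|\leq Ca^2.\end{equation}

\subsection*{The fixed point}
With $\vec u$ given by (\ref{ansatz}) and (\ref{ode}), we set
$$T\vec w=\Rp(\vec u\otimes\vec u)-A(s)^2\vec V_2.$$
Fix $x$, and write $s=s(x)$ and $s'=s(y)$. From (\ref{slow}), (\ref{VU}) and (\ref{Aest}), we get
$$|y|^\beta|\vec u(y)-A(s)\vec U(y)|\leq C\big(a(s)^2+a(s)e^{-s/4}\big)e^{\frac7{20}|s-s'|},$$
and thus
$$|y|^{2\beta}\big|\vec u\otimes\vec u-A(s)^2\vec U\otimes\vec U\big|(y)\leq C\big(a(s)^3+a(s)^2e^{-s/4}\big)e^{|s-s'|/2}.$$
Moreover, $|\Rp(\vec U\otimes\vec U)-\vec V_2|\leq C(1+s)$. Indeed, for $|x|\geq1$, both terms are bounded. For $|x|<1$, the points $y\notin[-\pi,\pi)^d$ contribute $O(1)$ to $\vec U_2(x)$, and the kernels of $\Rp$ and $\mathcal{R}$ differ by $O(|y|)$ for $|y|<|x|$ and by $O(1)$ for $|y|>|x|$. By Lemma \ref{rem}, we obtain
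$$|x|^\beta|T\vec w(x)|\leq C(a^3+a^2e^{-s/4})\leq C\sqrt\epsilon\,(a^{5/2}+a^{3/2}e^{-s/4}).$$
Hence $T$ maps $\mathcal{W}$ into itself if $\epsilon$ is small. It is continuous, by continuous dependence in (\ref{ode}) and dominated convergence. Its range is relatively compact, by Lemma \ref{rem} and (\ref{Aest}). The Schauder--Tychonoff theorem provides a fixed point, for which
\begin{equation}\label{fix}\vec u=A(s)\vec V+\Rp(\vec u\otimes\vec u),\qquad|\vec u(x)|\leq Ca(s)|x|^{-\beta}.\end{equation}

\subsection*{The equation across the origin}
Equation (\ref{ode}) means that $(e^{-\gamma s}A)'=-e^{-\gamma s}Q_s(\vec u)$. Using (\ref{sym}) and $d=\gamma+2\beta$, we find, for $0<\delta<e^{-s}$,
\begin{equation}\label{flux}\int_{\delta<|y|<e^{-s}}(\vec u\otimes\vec u)^\circ\,dy=\left(e^{-\gamma s}A(s)-\delta^\gamma A(\ln\tfrac1\delta)\right)E.\end{equation}
The term $\delta^\gamma A(\ln\frac1\delta)$ tends to $0$ with $\delta$. This is clear if $\gamma>0$. If $\gamma=0$, it holds because
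\begin{equation}\label{aa}a(s)=\left(\epsilon^{1-k}+(k-1)cs\right)^{-\frac1{k-1}}.\end{equation}
For $F_\delta=\mathds{1}_{|y|>\delta}\,\vec u\otimes\vec u$, we have
$$BF_\delta(x)=\Kp(x)\int_{|y|<e^{-s(x)}}F_\delta^\circ\,dy+\Rp F_\delta(x).$$
By (\ref{fix}), (\ref{flux}) and Lemma \ref{rem}, this is bounded by $C|x|^{-\beta}$ and tends pointwise to $\vec u(x)$. Thus $BF_\delta\to\vec u$ in $L^1$, and $\vec u$ is divergence free, has mean value $0$ and satisfies the equation in Definition \ref{def}. When $\vec u\in L^2$, it is a weak solution in the usual sense.

\subsection*{Regularity and asymptotics}
Let $\rho=|x_0|>0$, and let $\zeta$ be a cut-off at scale $\rho$, supported in $B(x_0,\rho/2)$. Letting $\delta\to0$ in $BF_\delta$, we may write
\begin{equation*}\begin{split}\vec u(x)={}&\Kp*(\zeta\,\vec u\otimes\vec u)(x)+(\rho/4)^\gamma A(\ln\tfrac4\rho)\Kp(x)E\\&+\int\big(\Kp(x-y)-\mathds{1}_{|y|<\rho/4}\Kp(x)\big)\big((1-\zeta)\vec u\otimes\vec u\big)(y)\,dy.\end{split}\end{equation*}
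The last two terms are smooth in the interior of $\{\zeta=1\}$, and the first one gains a fixed amount of H\"older regularity over $\vec u\otimes\vec u$. A bootstrap on nested balls, after rescaling, shows that $\vec u$ is smooth outside $0$, with
\begin{equation}\label{deriv}|\nabla^n\vec u(x)|\leq C_n\,a(s)\,|x|^{-\beta-n}.\end{equation}
By (\ref{ansatz}), we have $\vec u=A(s)\vec U+O((a^2+ae^{-s/4})|x|^{-\beta})$, so that $\vec u$ is unbounded. Fixing $\epsilon$, we get (iii) for all small $\gamma>0$.

Now let $\gamma=0$. Since $a\to0$ and $\int_0^{+\infty}a^{k-1}ds=+\infty$, (\ref{zz}) implies that $A/a\to1$. The asymptotics in (i) and (ii) follow from (\ref{aa}), with $\vec\Phi=\vec U/c$ in case (i), and with $4\pi\vec U=\vec X_1$ and $(2c)^{-1/2}=4\pi\sqrt{48}$ in case (ii).

Let us write $\vec u=\sum_{j\geq0}\vec u_j$, with $\vec u_j$ smoothly localized in $|x|\approx2^{-j}$. By (\ref{deriv}), the Littlewood--Paley blocks satisfy
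$$2^{ld/2}\|\Delta_l\vec u_j\|_1\leq C\,a(j\ln2)\,2^{-|l-j|d/2}.$$
Together with (\ref{fix}), this shows that the norms of $\vec u$ in $B^{d/2}_{1,q}$ and in $L^{2,q}$ are controlled by $\|(a(j\ln2))_j\|_{\ell^q}$. For $q>k-1$, this quantity is finite and tends to $0$ with $\epsilon$. Finally, by (\ref{flux}) with $s=0$, different values of $\epsilon$ give different solutions. Theorem \ref{point} is proved.\\

\noindent\textbf{Remark: } In case (ii), let $\vec u^\delta$ be obtained from $\vec u$ by any smooth mollifier supported in $B(0,\delta)$ and scaled in the usual way. Since $a\to0$, (\ref{deriv}) gives $\int_{|x|<2\delta}|\vec u^\delta|^2dx\to0$, and $|\vec u^\delta\otimes\vec u^\delta-\vec u\otimes\vec u|\leq C\delta a^2|x|^{-3}$ for $|x|>2\delta$. Hence $\vec u^\delta\otimes\vec u^\delta-F_{2\delta}\to0$ in $L^1$, and $\mathbb{P}(\vec u^\delta\cdot\vec\nabla\vec u^\delta)\to\Delta\vec u$ in $\mathcal{D}'$.

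\section{Steady solutions below the Lions exponent.}

In this section, $0<\beta<\frac d2$, so that $0<\gamma<d$. In the spirit of \cite{DEL}, a \emph{subsolution} is a smooth pair $(\vec u,R)$ on $\T^d$, with $R$ symmetric and positive definite, such that
$$\vec u=B(\vec u\otimes\vec u+R).$$
Its mass is $m(R)=\int\tr R\,dx$. Every smooth divergence free field $\vec u$ with mean value $0$ is part of a subsolution: take for $R$ the matrix
$$(-\Delta)^{\alpha-1}(\nabla\vec u+\nabla\vec u^{\,T})-\vec u\otimes\vec u,$$
plus a large enough multiple of $\Id$.

\subsection*{The building block}
If $F$ is smooth and compactly supported in $\R^d$, then $|K*F|\leq C(1+|x|)^{\beta-d}$. As $\gamma>0$, we have $K*F\in L^2$.

\begin{lemma}\label{phi} There exists a $G$-invariant $\varphi\in\mathcal{C}^\infty_c(\R^d)$, with $\varphi\geq0$ and $\int\varphi=1$, such that $\vec v=K*(\varphi E)$ satisfies $\int(\vec v\otimes\vec v)^\circ dx=bE$ with $b>0$.
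\end{lemma}
\begin{proof} By (\ref{sym}) and Plancherel's formula,
$$b|E|^2=(2\pi)^{-d}\int|\hat\varphi(\xi)|^2|\xi|^{-2\beta}\mu(\xi/|\xi|)\,d\xi.$$
If $d\geq3$, any radial $\varphi$ will do, by (\ref{mean}). If $d=2$, we take $\varphi(x)=\frac12\varphi_0(x_1/2,x_2)$ with $\varphi_0$ radial. Then $b$ is a positive multiple of
$$-\int_0^{2\pi}(1+3\cos^2\theta)^{-\gamma/2}\sin^22\theta\,\cos2\theta\,d\theta.$$
The first factor is a decreasing function of $\cos2\theta$. Grouping $\theta$ with $\frac\pi2-\theta$, we see that $b>0$.
\end{proof}

We fix a symmetric matrix field $F\in\mathcal{C}_c^\infty$ such that $\int F=\int\vec v\otimes\vec v$ and $\|F-\vec v\otimes\vec v\|_1\leq\frac b{8d}$. For $\tau>0$, we define
$$\Sigma=\tau\varphi\,\vec e_1\otimes\vec e_1+\tau^2F,\qquad\vec W=K*\Sigma=\tau\vec v+\tau^2K*F.$$
There exists $\tau_0\in(0,\frac1{2b}]$ such that, for $\tau\leq\tau_0$,
\begin{equation}\label{block}\begin{gathered}\int\Sigma^\circ dx=(\tau+b\tau^2)E,\qquad\|\tau^2F-\vec W\otimes\vec W\|_1\leq\frac{b\tau^2}{4d},\\|\vec W(x)|\leq C\tau(1+|x|)^{\beta-d}.\end{gathered}\end{equation}

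\begin{proposition}\label{step} Let $(\vec u,R)$ be a subsolution, $0<\tau\leq\tau_0$ and $\delta>0$. For every small enough $\epsilon>0$, there is a subsolution $(\vec u+\vec w,R')$ such that
$$m(R')\leq(1-\tfrac{b\tau}4)\,m(R),\qquad\|\vec w\|_2^2\leq C\tau\,m(R),\qquad\|\vec w\|_1\leq\delta,$$
$$2^{-j\beta}\|\Delta_j\vec w\|_\infty\leq C\tau\min\big((2^j\epsilon)^{-\beta},(2^j\epsilon)^\gamma\big)+\delta\,2^{-j\beta}\quad(j\geq0),$$
where $C$ depends only on $d$ and $\alpha$.
\end{proposition}

\begin{proof} Let $h=\kappa\epsilon^{\gamma/d}$, where $\kappa>0$ is small, depending on $R$ and $\tau$. All limits are taken as $\epsilon\to0$; note that $\epsilon/h\to0$.

We divide $\T^d$ into equal cubes $\Omega$ of side $\ell\in[\sqrt h,2\sqrt h]$. For each eigenvalue $\lambda$ of $\int_\Omega R\,dx$, with eigenvector $\vec n$ in an orthonormal eigenbasis, we choose $\lfloor\lambda\epsilon^{-\gamma}/(\tau+b\tau^2)\rfloor$ points $x_i\in\Omega$, and we attach to them a rotation $O_i$ such that $O_i\vec e_1=\vec n$. A cube receives at most $\|\tr R\|_\infty\tau^{-1}\kappa^d(\ell/h)^d$ points. For $\kappa$ small, we can thus take the balls $B(x_i,h)$ disjoint and contained in their cubes. The total number $N$ of points satisfies
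\begin{equation}\label{number}N\epsilon^\gamma\leq\frac{m(R)}{\tau+b\tau^2}.\end{equation}
With $y_i=O_i^T(x-x_i)/\epsilon$, we define
$$S=\sum_i\epsilon^{-2\beta}O_i\Sigma(y_i)O_i^T,\qquad\vec z=\sum_i\mathds{1}_{B(x_i,h)}\,\epsilon^{-\beta}O_i\vec W(y_i),$$
and $\vec w=B(S-R)$.

We first check that $\|\vec w-\vec z\|_\infty\to0$. The field $S$ is bounded in $L^1$. On each cube, $|\int_\Omega(S-R)^\circ dx|\leq C\epsilon^\gamma$, and $\epsilon^\gamma\ell^{-d}\to0$. Hence $S^\circ\to R^\circ$ weakly as measures. For a fixed small $\rho$, we cut $\Kp$ into a smooth kernel and a kernel $K_\rho$ which is supported in $B(0,2\rho)$ and equal to $\Kp$ on $B(0,\rho)$. The contribution of the smooth kernel to $\vec w$ tends to $0$ uniformly, and $|K_\rho*R|\leq C\|R\|_\infty\rho^\beta$. In $K_\rho*S(x)$, the block with $|x-x_i|<h$, if there is one, gives $\vec z(x)+O(\epsilon^\gamma)$. The other blocks give at most
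$$C\epsilon^\gamma\sum_{h\leq|x-x_i|\leq3\rho}|x-x_i|^{\beta-d}\leq C\epsilon^\gamma h^{-d}\rho^\beta=C\kappa^{-d}\rho^\beta.$$
As $\rho$ is arbitrary, the claim follows.

By (\ref{block}), we have $|\vec z|\leq C\tau\epsilon^\gamma(\epsilon+|x-x_i|)^{\beta-d}$ on $B(x_i,h)$. Hence $\|\vec z\|_2^2\leq C\tau^2N\epsilon^\gamma\leq C\tau m(R)$, and $\|\vec z\|_1\leq C\tau N\epsilon^\gamma h^\beta\to0$. Moreover,
$$\rho^{\beta-d}\int_{B(x,\rho)}|\vec z|\,dy\leq\left\{\begin{array}{ll}C\tau\min\big((\rho/\epsilon)^\beta,(\epsilon/\rho)^\gamma\big)&\text{if }\rho\leq h,\\[2pt] C\tau\kappa^{-d}h^\beta\rho^\beta&\text{if }\rho\geq h.\end{array}\right.$$
Taking $\rho=2^{-j}$, we obtain the three estimates on $\vec w$.

We now turn to the stress. Since $\vec u+\vec w=B(\vec u\otimes\vec u+S)$, we must take, up to a multiple of $\Id$,
$$R'=S-\vec w\otimes\vec w-\vec u\otimes\vec w-\vec w\otimes\vec u=P+D,$$
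where $P\geq0$ is the part of $S$ which comes from $\tau\varphi\,\vec e_1\otimes\vec e_1$, and $D$ is smooth. We have $\int\tr P=\tau N\epsilon^\gamma$ and, by (\ref{block}), $\|D\|_1\leq\frac{b\tau^2}{4d}N\epsilon^\gamma+o(1)$. The choice $R'=P+D+\sqrt{|D|^2+\epsilon^2}\,\Id$ is positive definite. By (\ref{number}),
$$m(R')\leq\tau N\epsilon^\gamma+2d\|D\|_1+o(1)\leq\frac{1+b\tau/2}{1+b\tau}\,m(R)+o(1).$$
As $b\tau\leq\frac12$, the last quotient is at most $1-b\tau/3$.
\end{proof}

\subsection*{The iteration}
We start from a subsolution $(\vec u_0,R_0)$ and apply Proposition \ref{step} repeatedly, with $\tau_n=1/(n+n_0)$, $n_0\geq1/\tau_0$, and $\epsilon_n=2^{-j_n}$, where $j_n$ is strictly increasing. We write $\vec u_{n+1}=\vec u_n+\vec w_n$ and $m_n=m(R_n)$. We choose $\delta_n$ so that
$$\delta_n\leq2^{-n}\tau_n,\qquad\delta_n\sum_{l<n}\|\vec w_l\|_\infty\leq\tau_nm_n.$$
As $\sum\tau_n=+\infty$, we have $m_n\to0$. As $\tau_nm_n\leq\frac4b(m_n-m_{n+1})$, we have
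$$\Big\|\sum_{n=p}^{p'}\vec w_n\Big\|_2^2\leq\sum_{n\geq p}\Big(\|\vec w_n\|_2^2+2\|\vec w_n\|_1\sum_{l<n}\|\vec w_l\|_\infty\Big)\leq Cm_p.$$
Thus $\vec u_n$ converges in $L^2$, and its limit satisfies $\vec u=B(\vec u\otimes\vec u)$. Young's inequality for sequences gives, for every $q>1$,
$$\|\vec u-\vec u_0\|_{B^{-\beta}_{\infty,q}}\leq C\|(\tau_n)\|_{\ell^q}\leq C_q\,n_0^{1/q-1}.$$
This proves the approximation property. If $\vec u_0\neq0$ and $n_0$ is large, then $\vec u\neq0$. Since $\|\vec u-\vec u_0\|_2^2\leq Cm_0$, we get small solutions by starting from a small multiple of a fixed field. Theorem \ref{below} is proved.

Theorem \ref{main} follows. The cases $\alpha\leq\frac12$ and $\alpha>\frac{d+2}4$ are given by \cite{CHE}, the case $\frac12<\alpha<\frac{d+2}4$ by Theorem \ref{below}, and the endpoint by Theorem \ref{point} (i).

\section{Isolated singularities of 2D steady solutions.}

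In this section, $d=2$ and $\alpha=1$. We work on $\R^2$, with $s=\ln(1/|x|)\in\R$, and we assume no symmetry. In view of (\ref{stresslet}), we define
$$\mathcal{Q}_s(\vec u)=\frac{e^{-2s}}{4\pi}\int_{S^1}(u_1+iu_2)^2(e^{-s}\sigma)\,d\sigma.$$
A direct computation gives
\begin{equation}\label{cubic}\mathcal{Q}_s(\vec X_A+\vec Y_A)=\tfrac1{96}|A|^2A.\end{equation}

\begin{lemma}\label{normal} There exist absolute constants $\epsilon_1>0$ and $C$ with the following property. Assume that $|x||\vec u|\leq\epsilon_1$ on $\R^2\setminus\{0\}$, and that
\begin{equation}\label{repr}\vec u=\vec X_{A(s)}+\mathcal{R}(\vec u\otimes\vec u)+\vec h,\qquad A'=-\mathcal{Q}_s(\vec u),\qquad|x||\vec h|\leq\eta(s),\end{equation}
where $\eta(s')\leq\eta(s)e^{|s-s'|/8}$ for all $s,s'$. Let $\nu=|A|+\eta$. Then $|x||\vec u|\leq2\nu(s)$, and, whenever $\nu(s)\leq1$,
\begin{equation}\label{nf}\left|A'+\tfrac1{96}|A|^2A\right|\leq C(\nu^4+\nu\eta).\end{equation}
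\end{lemma}
\begin{proof} We fix $s$ and write $s'=s(y)$; the functions $A$, $\eta$ and $\nu$ are evaluated at $s$ unless otherwise stated. By (\ref{repr}) and Lemma \ref{rem}, if $|y|^2|\vec u(y)|^2\leq Le^{\lambda|s-s'|}$ for all $y$, with $\frac18\leq\lambda\leq\frac12$, then $|A(s')-A|\leq CLe^{\lambda|s-s'|}$ and
\begin{equation}\label{aux}|y||\vec u(y)-\vec X_A(y)|\leq(CL+\eta)\,e^{\lambda|s-s'|}.\end{equation}
Let $M=\sup_ye^{-|s-s'|/8}|y||\vec u(y)|$. With $L=\epsilon_1M$ and $\lambda=\frac18$, (\ref{aux}) gives $M\leq\nu+C\epsilon_1M$. Hence $M\leq2\nu$ if $\epsilon_1$ is small. We then use (\ref{aux}) with $L=4\nu^2$ and $\lambda=\frac14$, and get
$$|y|^2|\vec u\otimes\vec u-\vec X_A\otimes\vec X_A|\leq C\nu(\nu^2+\eta)\,e^{\frac38|s-s'|}.$$
By Lemmas \ref{rem} and \ref{second}, if $\nu\leq1$, we have $|x||\vec u-\vec X_A-\vec Y_A|\leq C(\nu^3+\eta)$ on the circle $|x|=e^{-s}$. We conclude with (\ref{cubic}).
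\end{proof}

\begin{proof}[Proof of Theorem \ref{class}] After a rescaling, $\vec u$ is a solution for $0<|x|\leq1$, with $|x||\vec u|\leq\epsilon_1$. We extend it by $0$ for $|x|>1$.

We first establish (\ref{repr}). Let $F=\vec u\otimes\vec u$, $A_1(s)=-\int_0^s\mathcal{Q}_{s'}(\vec u)\,ds'$ and $\vec u_1=\vec X_{A_1(s)}+\mathcal{R}F$. For $|x|>\delta$, we have
$$\vec u_1(x)=\vec X_{A_1(\ln\frac1\delta)}(x)+\int\big(K(x-y)-\mathds{1}_{|y|<\delta}K(x)\big)F(y)\,dy.$$
Thus $\vec u-\vec u_1$ solves the homogeneous Stokes system in the punctured disc, and is $O((1+s)/|x|)$. We expand its biharmonic stream function in Fourier series in $\theta$. This shows that $\vec u-\vec u_1$ is the sum of a field $(b_1\vec e_r+b_2\vec e_\theta)/r+\vec X_{A_2}$, of the flow generated by a point force, and of a smooth solution. Let $A=A_1+A_2$. As $x\to0$, we have $|x||\vec u|\to0$, and $|x||\mathcal{R}F|\to0$ by dominated convergence. Looking at the Fourier coefficients on circles, we find that $b_1=b_2=0$ and that $A(s)\to0$ as $s\to+\infty$. Hence (\ref{repr}) holds with $\eta=C_0e^{-s/8}$ for some $C_0$. By Lemma \ref{normal}, $|A'|\leq C\nu^2$. There are now two cases.

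Assume that $|A|<\eta$ for all large $s$. Then $\vec u=O(|x|^{-7/8})$, so that $F\in L^1$ and $A(s)=\int_s^{+\infty}\mathcal{Q}_{s'}(\vec u)\,ds'$. Thus $\vec u=K*F+\vec h$, where $\vec h$ is, near $0$, the sum of the flow of a point force and of a smooth Stokes flow. This equality improves the bound on $\vec u$ successively to $|x|^{-3/4}$, $|x|^{-1/2}$ and $\ln(1/|x|)$. If the point force vanishes, one more step shows that $\vec u$ is bounded, and it is then smooth. This is (a).

Otherwise, $|A|\geq\eta$ for arbitrarily large $s$. For large $s$, the inequality $|A|\geq\eta$ implies that $|A'|\leq C|A|^2\leq|A|/16$, so that it persists. Then $|A'|/|A|\to0$, and $\eta\leq|A|^3$ for large $s$. Now (\ref{nf}) gives $A'=-\frac1{96}|A|^2A+O(|A|^4)$, that is,
$$(|A|^{-2})'=\tfrac1{48}+O(|A|),\qquad(\arg A)'=O(|A|^3).$$
Hence $|A|^{-2}=s/48+O(\sqrt s)$, and $\arg A=2\theta_0+O(s^{-1/2})$ for some $\theta_0$. By (\ref{aux}), $|x||\vec u-\vec X_{A(s)}|=O(1/s)$. This is (b).
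\end{proof}

\begin{corollary} Let $\vec u$ be a non-trivial solution of (\ref{steady}) on $\T^2$, with $\alpha=1$, which is smooth outside a finite set $Z$ and is $o(1/{\rm dist}(x,Z))$. Then, for some integer $N\geq1$,
$$\int_{{\rm dist}(x,Z)>\delta}|\vec u|^2\,dx=48\pi N\ln\ln\frac1\delta+O(1)\quad\text{as }\delta\to0.$$
\end{corollary}
\begin{proof} The formula holds with $N$ the number of points of type (b). If $N=0$, then $\vec u\in L^p$ for every finite $p$, and $\vec u=0$.
\end{proof}

Equation (\ref{nf}) also shows that a small amplitude grows as $|x|\to+\infty$. Thus, the existence of small solutions with critical decay in the plane, proved by Yamazaki \cite{YAM} under antisymmetry assumptions, fails for general small forces, even when the net force and the torque vanish. This agrees with the formal and numerical results of Guillod \cite{GUI}.

\begin{corollary} Let $F\in\mathcal{C}^\infty_c(\R^2)$ be a symmetric matrix field with $\int F^\circ dx\neq0$. There exists $\epsilon_F>0$ such that, for $0<|\lambda|\leq\epsilon_F$, the equations
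$$\Delta\vec u-\vec u\cdot\vec\nabla\vec u-\vec\nabla p=\lambda\Div F,\qquad\Div\vec u=0$$
have no solution on $\R^2$ with $|\vec u|\leq\epsilon_F/(1+|x|)$.
\end{corollary}
\begin{proof} The constants may depend on $F$. Such a solution satisfies $\vec u=K*(\vec u\otimes\vec u+\lambda F)$. Let $A_F\neq0$ be associated to $\int F$ by (\ref{stresslet}). Then (\ref{repr}) holds with
$$A(s)=\lambda A_F+\int_s^{+\infty}\mathcal{Q}_{s'}(\vec u)\,ds',\qquad\eta=C|\lambda|\min(1,e^{s/8}),$$
and it implies that $|A|\leq C\epsilon_F$ on $\R$. For $s\geq0$, we have $|A'|\leq C\epsilon_Fe^{-s}\nu$, so that $|A(0)|\geq|\lambda A_F|/2$ if $\epsilon_F$ is small. For $s\leq0$, as long as $|A|\geq|\lambda A_F|/4$, (\ref{nf}) gives
$$-|A|'\geq\tfrac1{100}|A|^3-C|\lambda|e^{s/8}|A|.$$
Hence the lower bound on $|A|$ persists as $s$ decreases, and $|A|$ cannot remain bounded. This is a contradiction.
\end{proof}

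\section{A remark on the theorems of Lions and of Koch and Tataru.}

For $\alpha=\frac{d+2}4$, the Cauchy problem
\begin{equation}\label{evol}\left\{\begin{split}&\partial_t\vec v+(-\Delta)^\alpha\vec v+\mathbb{P}\Div(\vec v\otimes\vec v)=0\\&\Div\vec v=0\\&\vec v(0,\cdot)=\vec v_0\end{split}\right.\end{equation}
has a unique global solution in $L^\infty_tL^2\cap L^2_tH^\alpha$ \cite{LIO}. For $d=3$, weak solutions of finite energy are known to be non-unique when $\alpha<\frac54$ \cite{LUT,BCV}. We obtain the endpoint.

\begin{corollary} Let $d\geq3$ and $\alpha=\frac{d+2}4$. For every divergence free $\vec v_0\in L^2(\T^d)$ with mean value $0$, the problem (\ref{evol}) has uncountably many weak solutions in $\mathcal{C}([0,+\infty),L^2)$.
\end{corollary}
\begin{proof} As $1<\alpha<\frac d2$ and $2\alpha-1=\frac d2$, the Sobolev embeddings give
$$\int|f||g||\nabla h|\,dx\leq C\|f\|_2\|g\|_{H^\alpha}\|h\|_{H^\alpha}.$$
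We look for $\vec v=\vec u_\epsilon+\vec w$, with $\vec u_\epsilon$ given by Theorem \ref{point} (i). The Galerkin approximations of
$$\partial_t\vec w+(-\Delta)^\alpha\vec w+\mathbb{P}\Div(\vec w\otimes\vec w+\vec u_\epsilon\otimes\vec w+\vec w\otimes\vec u_\epsilon)=0,\quad\vec w(0)=\vec v_0-\vec u_\epsilon,$$
satisfy
$$\frac12\frac d{dt}\|\vec w\|_2^2+(1-C\|\vec u_\epsilon\|_2)\,\|(-\Delta)^{\alpha/2}\vec w\|_2^2\leq0.$$
For $\epsilon$ small, we get a global solution $\vec w\in L^\infty_tL^2\cap L^2_tH^\alpha$ which decays exponentially in $L^2$. The trilinear estimate shows that $\partial_t\vec w\in L^2_tH^{-\alpha}$, so that $\vec w\in\mathcal{C}([0,+\infty),L^2)$. Since $\vec v(t)\to\vec u_\epsilon$ as $t\to+\infty$, these solutions are pairwise distinct.
\end{proof}

Finally, let $\alpha=1$ and $d\geq3$. As $B^{-1}_{\infty,2}\subset BMO^{-1}$, Theorem \ref{below} provides non-trivial steady solutions $\vec u$ which are arbitrarily small in $L^2\cap BMO^{-1}$. The solution of Koch and Tataru \cite{KOC} with initial value $\vec u$ is bounded at positive times, while $\vec u$ is not. Thus, the failure of uniqueness in $\mathcal{C}([0,T],BMO^{-1})$, observed in \cite{LEM} with a generalized product, occurs in these dimensions for ordinary weak solutions of finite energy.

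\end{document}
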